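\documentclass[a4paper]{amsart}
\usepackage{amssymb,mathtools,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\M}{\mathcal M}
\newcommand{\N}{\mathcal N}
\newcommand{\Pol}{\mathcal P}
\newcommand{\K}{\mathcal K}
\newcommand{\LL}{\mathcal L}
\newcommand{\cb}{\mathrm{cb}}
\newcommand{\re}{\operatorname{Re}}

\title[Fourier series in noncommutative $L_1$]{Polynomial filtrations, Calder\'on--Zygmund theory and Fourier series in noncommutative $L_1$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the Abel means of every integrable element over a free group converge bilaterally almost uniformly. So do the Bochner--Riesz means of order larger than $1$, and this threshold cannot be lowered. The corresponding maximal operators are of weak type $(1,1)$, as are the radial Fourier multipliers satisfying a H\"ormander condition of order $s>3/2$. The same holds, with larger orders, for Coxeter and right-angled Artin groups. We also obtain summation methods converging pointwise on all of $L_1$ for unimodular amenable groups and for discrete groups with Cowling--Haagerup constant $1$. The proofs rest on a Calder\'on--Zygmund decomposition that uses no martingales.
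\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The theorems of Lebesgue and Fatou recover every integrable function on the circle, almost everywhere, from the Fej\'er and Abel means of its Fourier series. For a noncommutative group the same question can be asked in the group von Neumann algebra. For convergence in norm it is the theory of approximation properties. That theory began with Haagerup's discovery \cite{Ha} that the functions $e^{-t|g|}$ are positive definite on a free group, and it led to the Cowling--Haagerup constant \cite{CH}. The pointwise theory, in which bilateral almost uniform (b.a.u.) convergence replaces convergence almost everywhere, is more recent.

Junge and Xu \cite{JX} proved maximal inequalities on $L_p$, $p>1$, for symmetric Markov semigroups, and hence the convergence of Haagerup's Abel means in that range. Hong, Wang and Wang \cite{HWW} found a summation method converging on $L_p$, $p>1$, for every countable amenable group. They also treated Bochner--Riesz means on free groups for $p\ge2$. Wang, Xia and Yao \cite{WXY} transferred the Fej\'er means of $\mathbb Z$ to unimodular amenable groups through a cocycle, and reached the Orlicz space $L\log^2L$.

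These arguments stop short of $L_1$ because they pass through interpolation or a conditional expectation, and neither preserves weak type $(1,1)$. Indeed, the maximal theorem for general symmetric Markov operators is false on $L_1$ \cite{Or}. Yeadon's ergodic theorem \cite{Ye} does hold on $L_1$, but it concerns the time averages of a semigroup. The Calder\'on--Zygmund decompositions of \cite{Pa,CCP} are built on Cuculescu's projections \cite{Cu}, so they need a martingale filtration adapted to the problem. Weak type estimates of Euclidean origin are available for symbols factoring through a homomorphism into $\mathbb R^d$ \cite{HWWX} and on quantum tori \cite{Lai}. No suitable filtration is known for the word length of a free group. The algebraic theory of \cite{JMPX} needs no filtration, but it gives $\mathrm{BMO}$ estimates in place of weak type.

This paper develops an $L_1$ theory in that setting. Let $\Gamma$ be a countable group with left regular representation $\lambda$ and von Neumann algebra $\LL(\Gamma)$. We allow coefficients in an arbitrary semifinite von Neumann algebra $\N$, and put $\M=\N\,\overline\otimes\,\LL(\Gamma)$, with the product trace $\tau$. No constant below depends on $\N$. The Fourier multiplier with symbol $m$ is
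\[
T_m\Big(\sum_g \widehat f(g)\otimes\lambda_g\Big)=\sum_g m(g)\widehat f(g)\otimes\lambda_g .
\]
We present the results under three headings and then describe the method.

\subsection*{Abel and Bochner--Riesz means}
Let $|\cdot|:\Gamma\to\{0,1,2,\dots\}$ be a length function, that is, a symmetric subadditive function vanishing at the identity. Let $P_z$ and $B_R^\delta$ be the multipliers with symbols
\[
e^{-z|g|}\qquad\text{and}\qquad \big(1-|g|/R\big)_+^\delta .
\]
We say that the length has \emph{order $D\ge0$} if it is conditionally negative definite and
\begin{equation}\label{eq:order}
\|P_z:\LL(\Gamma)\to\LL(\Gamma)\|_{\cb}\le C_0\big(|z|/\re z\big)^D,\qquad \re z>0 .
\end{equation}
The word length of a free group has order $1$. The word lengths of finitely generated Coxeter groups and right-angled Artin groups have finite order (Section~\ref{sec:lengths}).

\begin{theorem}\label{thm:means}
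Suppose that the length has order $D$, and let $\delta>D$. There is a constant $C$ such that for every $f\in L_1(\M)$ and $\alpha>0$ there is a projection $e\in\M$ with
\[
\tau(e^\perp)\le \frac{C\|f\|_1}{\alpha},\qquad
\sup_{t>0}\|eP_t(f)e\|_\infty\le\alpha,\qquad
\sup_{R>0}\|eB_R^\delta(f)e\|_\infty\le\alpha .
\]
For every $f\in L_1(\M)$, we have $P_tf\to f$ b.a.u.\ as $t\to0$ and $B_R^\delta f\to f$ b.a.u.\ as $R\to\infty$.
\end{theorem}

On a free group the theorem applies to every $\delta>1$, the range in which Mei and de la Salle \cite{MS} obtained uniform bounds in norm. Pointwise convergence fails for $\delta<1$ (Proposition~\ref{prop:sharp}).

\subsection*{A H\"ormander theorem of weak type}
The same decomposition handles singular integrals. Fix a real $\chi\in C_c^\infty(1/5,5)$ with $\sum_{n\in\mathbb Z}\chi(5^{-n}u)=1$ for $u>0$. For $m:[0,\infty)\to\mathbb C$, put
\[
\|m\|_{(s)}=|m(0)|+\sup_{t>0}\|\chi\, m(t\,\cdot)\|_{H^s(\mathbb R)} .
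\]

\begin{theorem}\label{thm:hormander}
Suppose that the length has order $D$, and let $s>D+\frac12$. The multiplier $T$ with symbol $m(|g|)$ satisfies
\[
\tau\big(1_{(\alpha,\infty)}(|Tf|)\big)\le \frac{C\|m\|_{(s)}\|f\|_1}{\alpha},\qquad f\in L_1(\M)\cap L_2(\M),\ \alpha>0 .
\]
\end{theorem}

For instance, on a free group the imaginary powers of the word length are of weak type $(1,1)$.

\subsection*{Amenable groups and complete metric approximation}
For a compact set $F$ of positive Haar measure in a unimodular group $G$, the Fej\'er symbol is $m_F(g)=|gF\cap F|/|F|$. Strong F{\o}lner sequences are recalled in Section~\ref{sec:amenable}. In a discrete group they are the usual F{\o}lner sequences.

\begin{theorem}\label{thm:amenable}
In each of the following cases the family $(T_{m_n})$ is of weak type $(1,1)$ with an absolute constant, and $T_{m_n}f\to f$ b.a.u.\ for every $f\in L_1(\N\,\overline\otimes\,\LL(G))$.
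\begin{enumerate}
\item $G$ is unimodular, amenable, locally compact and second countable, and $(m_n)$ are the Fej\'er symbols of a suitable subsequence of any given strong F{\o}lner sequence.
\item $G$ is a countable group with Cowling--Haagerup constant $1$, and $(m_n)$ is a suitable sequence of finitely supported symbols.
\end{enumerate}
\end{theorem}

The first case improves the space $L\log^2L$ of \cite{WXY} to $L_1$. The Fej\'er means and the maps $P_t$ are positive contractions. The interpolation theorem \cite[Theorem 3.1]{JX} therefore turns our weak type estimates for them into strong maximal inequalities with constants $O((p-1)^{-2})$ as $p\to1$, the order obtained in \cite{WXY} for amenable groups.

\subsection*{Stopping times without martingales}
Cuculescu's construction deletes, at each scale, the projection on which a conditional expectation of $f$ is large. We select instead a positive polynomial $\beta_k$, of degree bounded by the current scale, that correlates nearly as well as possible with the current function. We then damp that function on both sides by $(1+\eta\beta_k)^{-1}$. The trace of $f$ pays for all the dampings. Because $\eta$ is small, the accumulated weight varies slowly, and it can be moved across any multiplier that almost commutes with polynomials of lower degree.

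Testing against all smooth functions at once is the idea of the grand maximal function of Fefferman and Stein \cite{FS}. Damping a weight in place of deleting a set is in the spirit of the random covering argument in \cite{NT}. The energy estimate in Section~\ref{sec:hormander} is modelled on the one in Gundy's martingale decomposition \cite{PR}.

We do not decide the endpoint $\delta=1$ on free groups. Our examples also do not include infinite groups with property (T).

\section{Preliminary results and definitions}

\subsection{Maximal inequalities and pointwise convergence}
Let $(\M,\tau)$ be a von Neumann algebra with a normal semifinite faithful trace. We write $L_p=L_p(\M)$ and refer to \cite{PX} for these spaces. A family $(T_i)$ of linear maps on $L_1$ is of \emph{weak type $(1,1)$} with constant $C$ if for all $f\in L_1$ and $\alpha>0$ there is a projection $e$ with
\[
\tau(e^\perp)\le C\|f\|_1/\alpha\qquad\text{and}\qquad \sup_i\|eT_i(f)e\|_\infty\le\alpha .
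\]
By scaling, and by writing $f$ as a combination of four positive elements, it suffices to treat $f\ge0$ and one fixed value of $\alpha$. We say that $x_i\to x$ \emph{b.a.u.}\ if for every $\varepsilon>0$ there is a projection $e$ with $\tau(e^\perp)<\varepsilon$ and $\|e(x_i-x)e\|_\infty\to0$.

\begin{lemma}\label{lem:banach}
If $(T_i)$ is of weak type $(1,1)$ and $\|T_if-f\|_\infty\to0$ on a dense subspace of $L_1$, then $T_if\to f$ b.a.u.\ for every $f\in L_1$.
\end{lemma}

\begin{proof}
The family $(T_i-\mathrm{id})$ is also of weak type. Choose $f_j$ in the subspace with $\|f-f_j\|_1\le\varepsilon4^{-j}$, and let $e_j$ be the projection given for $f-f_j$ and $\alpha=2^{-j}$. Then $e=\bigwedge_{j\ge1}e_j$ satisfies $\tau(e^\perp)\le C\varepsilon$, and $\limsup_i\|e(T_if-f)e\|_\infty\le2^{-j}$ for every $j$.
\end{proof}

\subsection{Fourier multipliers and lengths of finite order}\label{sec:lengths}
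By the theorem of Gilbert and Bo\.zejko--Fendler \cite{BF}, $\|T_m\|_{\cb}\le C$ on $\LL(\Gamma)$ if and only if
\begin{equation}\label{eq:gilbert}
m(gh^{-1})=\langle\xi(g),\zeta(h)\rangle
\end{equation}
for Hilbert space valued functions with $\sup\|\xi\|\sup\|\zeta\|\le C$. Such a multiplier is normal and has norm at most $C$ on $\N\,\overline\otimes\,\LL(\Gamma)$. If $m(g^{-1})=m(g)$, then $\tau(T_m(x)y)=\tau(xT_m(y))$, and the same bound holds on $L_1$.

The following computation is classical, see \cite{HSS}. In a tree with a distinguished end, let $x=x_0,x_1,\dots$ be the ray from $x$ to that end. For $\re z>0$,
\[
e^{-zd(x,y)}=(1-e^{-2z})\sum_{k,l\ge0}e^{-z(k+l)}1_{\{x_k=y_l\}} .
\]
This is a factorization as in \eqref{eq:gilbert}, with constant
\[
\frac{|1-e^{-2z}|}{1-e^{-2\re z}}\le \frac{|z|}{\re z},
\]
and it is positive definite for real $z$. So a length has order $D$ whenever the metric $|gh^{-1}|$ is a sum of $D$ metrics pulled back from trees.

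This covers free groups of finite or countable rank, with $D=1$. It covers a right-angled Artin group on $D$ generators, through the Bass--Serre trees of its splittings along the generators. It also covers every finitely generated Coxeter group, whose word metric is a finite sum of tree metrics \cite{Ja}. Finally, Ozawa \cite{Oz} proved \eqref{eq:order} with $D=1$ for every hyperbolic group. Thus the word length of a hyperbolic group has order $1$ whenever it is conditionally negative definite.

\section{Stopping times along polynomial filtrations}\label{sec:stopping}

In this section $(\M,\tau)$ is any semifinite von Neumann algebra. We fix $0<\theta<1$, and $C$ denotes constants depending only on $\theta$.

\begin{definition}
A \emph{polynomial filtration} is an increasing sequence $(\Pol_n)_{n\ge0}$ of self-adjoint linear subspaces of $\M$, containing $1$, such that every product of five elements of $\Pol_n$ lies in $\Pol_{n+1}$. For $n\ge1$, let $\K_n$ be the set of linear maps $T$ on $L_1+\M$ with the following properties.
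\begin{enumerate}
\item[(K1)] $T$ is a contraction on $L_1$ and on $\M$, it preserves adjoints, and $\tau(T(x)y)=\tau(xT(y))$ for $x\in L_1$, $y\in\M$.
\item[(K2)] $T(\M)\subset\Pol_n$.
\item[(K3)] $\|T(ax)-aT(x)\|_\infty\le\theta^{n-l}\|a\|_\infty\|x\|_\infty$ for $l\le n$, $a\in\Pol_l$ and $x\in\M$.
\end{enumerate}
\end{definition}

The maps in $\K_n$ need not be positive. Write $L_a$ and $R_a$ for left and right multiplication by $a$. Taking adjoints and using duality, (K3) gives
\begin{equation}\label{eq:comm}
\|[T,L_a]\|,\ \|[T,R_a]\|\le\theta^{n-l}\|a\|_\infty\quad\text{on $L_1$ and on $\M$},\qquad a\in\Pol_l,\ l\le n .
\end{equation}

\begin{theorem}\label{thm:abstract}
Let $T_{n,j}\in\K_n$ for $n,j\ge1$, and let $\nu_j\ge0$ with $\sum_j\nu_j\le1$. The family of all maps
\[
\sum_j\gamma_jT_{n,j},\qquad n\ge1,\quad -\nu_j\le\gamma_j\le\nu_j,
\]
is of weak type $(1,1)$, with a constant depending only on $\theta$.
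\end{theorem}

We first construct the weights. Fix a positive $f\in L_1$, and choose $0<\eta\le1/4$, depending only on $\theta$, with $(1+\eta)^2\theta^{1/2}<1$. Put $w_0=1$ and $f_0=f$. Given $f_{k-1}$, let
\[
d_k=\sup\big\{\tau(f_{k-1}\beta)-\tau(\beta):\ \beta\in\Pol_k\cap L_1,\ 0\le\beta\le1\big\}\in[0,\tau(f)] .
\]
Choose $\beta_k$ in this set for which the difference is at least $d_k/2$, and define
\[
\phi_k=(1+\eta\beta_k)^{-1},\qquad w_k=\phi_1\cdots\phi_k,\qquad f_k=w_k^*fw_k .
\]
By the definition of $d_k$,
\begin{equation}\label{eq:positive}
\tau(f_{k-1}\beta)\le\tau(\beta)+d_k\|\beta\|_\infty\qquad\text{for all positive }\beta\in\Pol_k\cap L_1 .
\end{equation}
We also write
\[
\Phi_k(x)=\phi_kx\phi_k,\qquad \Psi_k(x)=w_k^*xw_k=\Phi_k\cdots\Phi_1(x).
\]
On every $L_p$ we have $\|\Phi_k\|\le1$ and $\|\Phi_k^{-1}\|\le(1+\eta)^2$. Since $\phi_k^{-1}\in\Pol_k$, induction on $k$ shows that
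\begin{equation}\label{eq:degree}
\phi_k^{-1}\phi_{k-1}^{-1}\cdots\phi_l^{-1}\ \text{ is a product of two elements of }\Pol_k\qquad(1\le l\le k).
\end{equation}

\begin{lemma}\label{lem:weights}
We have $\sum_k(d_k+\tau(\beta_k))\le C\tau(f)$. There is a projection $e_0$ with $\tau(e_0^\perp)\le4\tau(f)$ and $\|w_k^{-1}e_0\|_\infty\le\sqrt2$ for all $k$.
\end{lemma}

\begin{proof}
Functional calculus gives $\eta\beta_k\le1-\phi_k^2\le2\eta\beta_k$. Hence
\[
\tau(f_{k-1})-\tau(f_k)\ge\eta\,\tau(f_{k-1}\beta_k)\ge\eta\big(\tau(\beta_k)+d_k/2\big),
\]
and the first assertion follows by summation. The sequence $w_kw_k^*$ decreases to an element $h$ with
\[
\tau(1-h)=\sum_k\tau\big(w_{k-1}(1-\phi_k^2)w_{k-1}^*\big)\le2\eta\sum_k\tau(\beta_k)\le2\tau(f).
\]
Put $e_0=1_{[1/2,1]}(h)$, so that $\tau(e_0^\perp)\le4\tau(f)$. For $\varepsilon>0$,
\[
e_0(w_kw_k^*+\varepsilon)^{-1}e_0\le e_0(h+\varepsilon)^{-1}e_0\le2 .
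\]
Now let $\varepsilon\to0$.
\end{proof}

Put $\varepsilon_0=0$ and $\varepsilon_l=d_l+\tau(\beta_l)$ for $l\ge1$, and define
\[
E_k=\sum_{j\ge0}(j+5)\,2^{-j}(1+\eta)^{2j}\sum_{l=k}^{k+j+5}\varepsilon_l .
\]
Since $(1+\eta)^2<2$, Lemma~\ref{lem:weights} gives
\begin{equation}\label{eq:E}
\sum_{k\ge0}E_k\le C\tau(f),\qquad \tau(\beta_k)\le E_k\quad(k\ge1).
\end{equation}

The next lemma removes the positivity assumption from \eqref{eq:positive}. The absolute value of a polynomial is not a polynomial, so the proof uses the later stages of the construction.

\begin{lemma}\label{lem:test}
For $k\ge0$ and every self-adjoint $y\in\Pol_{k+2}\cap L_1$,
\[
|\tau(f_ky)|\le2\|y\|_1+CE_k\|y\|_\infty .
\]
\end{lemma}

\begin{proof}
Assume $\|y\|_\infty=1$. The binomial series gives, for $|t|\le1$,
\[
|t|=\sum_{i\ge0}c_i\,t^2(1-t^2)^i,\qquad 0<c_i=4^{-i}\binom{2i}{i}\le(i+1)^{-1/2}.
\]
Let $p_j(t)$ be the sum of the terms with $4^j\le i+1<4^{j+1}$. Then $0\le p_j\le2^{-j}$ on $[-1,1]$, and $p_j$ has degree at most $5^{j+2}$. So $y_j=p_j(y)$ satisfies
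\[
y_j\in\Pol_{k+j+4},\qquad 0\le y_j\le2^{-j},\qquad \sum_jy_j=|y| .
\]

Fix $j$, and put $N=k+j+5$ and $V=\phi_{N-1}^{-1}\cdots\phi_{k+1}^{-1}$. Then $f_k=V^*f_{N-1}V$. By \eqref{eq:degree}, $Vy_jV^*$ is a product of five elements of $\Pol_{N-1}$, so it lies in $\Pol_N$. Therefore \eqref{eq:positive} gives
\begin{align*}
\tau(f_ky_j)=\tau(f_{N-1}Vy_jV^*)&\le\|Vy_j^{1/2}\|_2^2+2^{-j}\|V\|_\infty^2\,d_N\\
&\le2\tau(y_j)+2^{1-j}\|V-1\|_2^2+2^{-j}\|V\|_\infty^2\,d_N .
\end{align*}
We have $\|V\|_\infty\le(1+\eta)^{j+4}$. Telescoping the product and using $\|\beta_l\|_2^2\le\tau(\beta_l)$, we also get
\[
\|V-1\|_2^2\le(1+\eta)^{2j+8}\Big(\sum_{k<l<N}\|\beta_l\|_2\Big)^2\le(1+\eta)^{2j+8}(j+4)\sum_{k<l<N}\tau(\beta_l).
\]
Sum over $j$ and use $|\tau(f_ky)|\le\tau(f_k|y|)$.
\end{proof}

We shall convert such estimates into decompositions as follows.

\begin{lemma}\label{lem:split}
Let $x\in L_1$ be self-adjoint and $K>0$. Suppose that
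\[
|\tau(xs)|\le K\|s\|_1+E\|s\|_\infty
\]
for all self-adjoint $s\in L_1\cap\M$. Then $x=x^0+x^1$, with self-adjoint terms satisfying
\[
\|x^0\|_\infty\le2K,\qquad \|x^0\|_1\le\|x\|_1,\qquad \|x^1\|_1\le2E .
\]
\end{lemma}

\begin{proof}
Put $p=1_{(2K,\infty)}(|x|)$ and $x^1=xp$. Testing with $s=\operatorname{sgn}(x)p$ gives
\[
\|x^1\|_1\le K\tau(p)+E\le\tfrac12\|x^1\|_1+E .\qedhere
\]
\end{proof}

It remains to move the weights across the operators. For $T\in\K_n$, put $T^w=\Psi_{n-1}T\Psi_{n-1}^{-1}$, so that
\[
w_{n-1}^*T(f)w_{n-1}=T^w(f_{n-1}).
\]

\begin{lemma}\label{lem:conj}
For $T\in\K_n$, the map $T^w$ has norm at most $C$ on $L_1$ and on $\M$.
\end{lemma}

\begin{proof}
The Leibniz rule for commutators gives
\begin{gather}
T^w-T=\sum_{1\le l<n}\Phi_{n-1}\cdots\Phi_l\,[T,\Phi_l^{-1}]\,\Phi_{l+1}^{-1}\cdots\Phi_{n-1}^{-1},\label{eq:tele}\\
[T,\Phi_l^{-1}]=\eta\,[T,L_{\beta_l}]R_{1+\eta\beta_l}+\eta\,L_{1+\eta\beta_l}[T,R_{\beta_l}].\label{eq:tele2}
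\end{gather}
By \eqref{eq:comm}, the $l$-th term of \eqref{eq:tele} has norm at most $C\big((1+\eta)^2\theta\big)^{n-l}$. These bounds are summable by the choice of $\eta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:abstract}]
Let $f\ge0$ and $T\in\K_n$, and write $w=w_{n-1}$. For a self-adjoint $s\in L_1\cap\M$,
\[
\tau\big(w^*T(f)w\,s\big)=\tau(f_{n-1}y),\qquad y=w^{-1}T(wsw^*)(w^{-1})^* .
\]
The map $s\mapsto y$ is the transpose of $T^w$, so $\|y\|_p\le C\|s\|_p$ for $p=1,\infty$. The element $y$ is self-adjoint, and it belongs to $\Pol_{n+1}$ by (K2) and \eqref{eq:degree}. Lemma~\ref{lem:test} yields
\[
\big|\tau\big(w^*T(f)w\,s\big)\big|\le C\|s\|_1+CE_{n-1}\|s\|_\infty .
\]
By Lemma~\ref{lem:split}, there are positive elements $b_{n,j}$ with
\[
\pm\, w_{n-1}^*T_{n,j}(f)w_{n-1}\le C+b_{n,j},\qquad \tau(b_{n,j})\le CE_{n-1}.
\]

Let $e_0$ be the projection of Lemma~\ref{lem:weights}, and put
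\[
c_n=w_{n-1}^{-1}e_0,\qquad b=\sum_{n,j}\nu_j\,c_n^*b_{n,j}c_n .
\]
Then $b=e_0be_0$, and $\tau(b)\le C\tau(f)$ by \eqref{eq:E}. For every $n$ and all admissible coefficients,
\[
\pm\, e_0\Big(\sum_j\gamma_jT_{n,j}(f)\Big)e_0\le C+b .
\]
The projection $e=e_01_{[0,1]}(b)$ has $\tau(e^\perp)\le C\tau(f)$, and compression by $e$ bounds all these operators by $C+1$.
\end{proof}

\section{Applications to pointwise convergence}

\subsection{Commutators of radial multipliers}\label{sec:radial}
Let $\Gamma$ have a length of order $D$, and let $\M=\N\,\overline\otimes\,\LL(\Gamma)$. An element has \emph{degree at most $r$} if its Fourier coefficients vanish for $|g|>r$. Constants may now depend on $D$, $C_0$ and the smoothness parameters.

Fix $\kappa\in C_c^\infty(-1,1)$ with $0\le\kappa\le1$ and $\kappa=1$ on $[-1/2,1/2]$. If $\varphi\in C_c^\infty(\mathbb R)$, Fourier inversion for $e^u\varphi(u)$ gives a Schwartz function $h$ with
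\begin{equation}\label{eq:calculus}
T_{\varphi(|\cdot|/R)}=\int_{\mathbb R}h(y)\,P_{(1-iy)/R}\,dy,\qquad R>0 .
\end{equation}
By \eqref{eq:order}, these multipliers are completely bounded, uniformly in $R$.

\begin{lemma}\label{lem:duhamel}
Let $t=\re z>0$ and $\sigma=|z|/t$. If $a\in\M$ has degree at most $r$, where $0<r\le1/t$, then for all $x\in\M$,
\[
\|P_z(ax)-aP_z(x)\|_\infty\le C\sigma^{2D+1}(rt)^{1/2}\|a\|_\infty\|x\|_\infty .
\]
\end{lemma}

\begin{proof}
The expression is separately weak$^*$ continuous in $a$ and $x$. By Kaplansky's theorem, followed for $a$ by the multiplier $\kappa(|\cdot|/2r)$, we may assume that $a$ and $x$ have finite Fourier support. This replaces $r$ by $2r$, which only affects the constants.

Let $A$ be the multiplier with symbol $|g|$, and define
\[
Q(x,y)=\tfrac12\big(A(x^*)y+x^*A(y)-A(x^*y)\big)=\sum_{g,h}K(g,h)\,\widehat x(g)^*\widehat y(h)\otimes\lambda_{g^{-1}h},
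\]
where $K(g,h)=\frac12(|g|+|h|-|g^{-1}h|)$. The kernel $K$ is positive definite, so
\[
\|Q(x,y)\|_\infty^2\le\|Q(x,x)\|_\infty\|Q(y,y)\|_\infty .
\]
For $u>0$ we have $e^{-u|g^{-1}h|}=e^{-u|g|}e^{-u|h|}e^{2uK(g,h)}$, and $e^{2uK}-2uK$ is positive definite. This gives the familiar gradient estimate (compare \cite{JM})
\begin{equation}\label{eq:gradient}
2u\,Q(P_ux,P_ux)\le P_u(x^*x)\le\|x\|_\infty^2 .
\end{equation}

By \eqref{eq:calculus}, $\|Aa\|_\infty\le Cr\|a\|_\infty$, and $a^*=P_{1/r}(a')$ with $\|a'\|_\infty\le C\|a\|_\infty$. Hence $\|Q(a^*,a^*)\|_\infty\le Cr\|a\|_\infty^2$. For $0<u<1$, put
\[
v_u=P_{uz}x=P_{ut/2}P_{u(z-t/2)}x .
\]
Then \eqref{eq:order} and \eqref{eq:gradient} give
\[
\|v_u\|_\infty\le C\sigma^D\|x\|_\infty,\qquad \|Q(v_u,v_u)\|_\infty^{1/2}\le C\sigma^D(ut)^{-1/2}\|x\|_\infty .
\]
Differentiating $u\mapsto P_{(1-u)z}(av_u)$, we obtain
\[
aP_z(x)-P_z(ax)=z\int_0^1P_{(1-u)z}\big(A(a)v_u-2Q(a^*,v_u)\big)\,du .
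\]
The norm of the right side is at most $C|z|\sigma^{2D}\big(r+(r/t)^{1/2}\big)\|a\|_\infty\|x\|_\infty$, which proves the lemma.
\end{proof}

Let $R_n=R_0\Lambda^n$, with $R_0>0$ and $\Lambda\ge5$. The spaces $\Pol_n$ of elements of degree at most $R_n$ form a polynomial filtration.

\begin{lemma}\label{lem:atoms}
Let $0<\varepsilon\le1$ and $\theta=\Lambda^{-\varepsilon/(2D+2)}$. For $j\ge0$, the multipliers with symbols
\[
\kappa(u)\cos(ju)\quad\text{and}\quad\kappa(u)\sin(ju),\qquad u=|g|/R_n,
\]
belong to $C(1+j)^{D+\varepsilon}\K_n$.
\end{lemma}

\begin{proof}
The symbols are real and symmetric, and they vanish for $|g|\ge R_n$. By \eqref{eq:calculus} with $\varphi=\kappa$, the multiplier with symbol $\kappa(u)e^{\pm iju}$ is
\[
\int_{\mathbb R} h(y)\,P_{(1-i(y\pm j))/R_n}\,dy .
\]
Its norm is at most $C(1+j)^D$. Let $l\le n$. Its commutator with a contraction in $\Pol_l$ is bounded by $C(1+j)^D$, and also, by Lemma~\ref{lem:duhamel}, by $C(1+j)^{2D+1}\Lambda^{-(n-l)/2}$. The geometric mean of these two bounds, with exponent $\varepsilon/(D+1)$ on the second, is $C(1+j)^{D+\varepsilon}\theta^{n-l}$.
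\end{proof}

\subsection{Abel and Bochner--Riesz means}

\begin{proof}[Proof of Theorem~\ref{thm:means}]
The length is integer-valued, so $B_R^\delta=B_1^\delta$ for $R\le1$. We may therefore assume $R\ge1$. Take $R_n=5^n$, and fix $0<\varepsilon\le1$ with $D+\varepsilon<\delta$. Choose $n\ge1$ with $R_{n-1}\le2R<R_n$, and put $\rho=R/R_n\in[1/10,1/2)$.

The function $\kappa(u)(1-u/\rho)_+^\delta$ is smooth except for a power singularity of order $\delta$ at $u=\rho$. Its Fourier series $\sum_{j\ge0}(a_j\cos ju+b_j\sin ju)$ on $[-\pi,\pi]$ therefore has real coefficients with
\[
|a_j|+|b_j|\le C(1+j)^{-1-\delta},
\]
uniformly in $\rho$. For $u=|g|/R_n$,
\[
\big(1-|g|/R\big)_+^\delta=\sum_{j\ge0}\big(a_j\,\kappa(u)\cos ju+b_j\,\kappa(u)\sin ju\big).
\]
Only the coefficients depend on the position of $R$ within its scale. Since $\sum_j(1+j)^{D+\varepsilon-1-\delta}<\infty$, Lemma~\ref{lem:atoms} and Theorem~\ref{thm:abstract} show that $(B_R^\delta)_{R>0}$ is of weak type $(1,1)$. They also show that these maps are uniformly bounded on $L_1$.

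The Abel means are averages of the Bochner--Riesz means:
\[
P_t=c_\delta\int_0^\infty B^\delta_{v/t}\;v^\delta e^{-v}\,dv,\qquad c_\delta^{-1}=\int_0^\infty v^\delta e^{-v}\,dv .
\]
Thus the same projection works for them. Finally, both families converge in operator norm on finitely supported elements with coefficients in $L_1(\N)\cap\N$. Lemma~\ref{lem:banach} completes the proof.
\end{proof}

The proof applies without change to the symbols $(1-|g|^2/R^2)_+^\delta$ used in \cite{HWW}.

\begin{proposition}\label{prop:sharp}
Let $\Gamma$ be the free group of finite rank $d\ge2$, and let $0\le\delta<1$. There is $f\in L_1(\LL(\Gamma))$ for which $B_R^\delta f$ does not converge b.a.u.
\end{proposition}

\begin{proof}
Put $q=2d-1$ and $u_k=q^{-k/2}\sum_{|g|=k}\lambda_g$. The radial subalgebra is $L_\infty([0,\pi],\mu)$, where $\mu$ has density comparable to $\sin^2t$, and
\[
u_k(t)=\frac{\sin (k+1)t-q^{-1}\sin (k-1)t}{\sin t},\qquad k\ge1;
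\]
see \cite{FP}. We have $\|u_k\|_2^2=1+1/q$ and $\sup_k\|u_k\|_{5/2}<\infty$. By the Paley--Zygmund inequality there is $c>0$ such that $u_k$ or $-u_k$ is at least $c$ on a set of measure at least $c$. Consequently
\begin{equation}\label{eq:lower}
\|eu_ke\|_\infty\ge c\qquad\text{for every projection $e$ with }\tau(e^\perp)<c .
\end{equation}
Also $\|u_k\|_\infty\ge2k/3$. By uniform boundedness there is $f\in L_1(\mu)$ for which $k^{-\delta}\tau(fu_k)$ is unbounded. Its homogeneous component of degree $k$ is
\[
f^{(k)}=\tau(fu_k)\,u_k/\|u_k\|_2^2 .
\]

Put $h(R)=c'\int_R^\infty(v-R)^{-\delta}\kappa''(v)\,dv$. This function is integrable and vanishes for $R>1$. For a suitable $c'$, Fubini's theorem gives $\kappa(u)=\int_u^\infty(R-u)^\delta h(R)\,dR$. Hence
\[
f^{(k)}=\int_0^{k+1}R^\delta B_R^\delta(f)\,h(R-k)\,dR .
\]
If $B_R^\delta f$ converged b.a.u., there would be a projection $e$ with $\tau(e^\perp)<c$ and $\sup_R\|eB_R^\delta(f)e\|_\infty<\infty$. Then $\|ef^{(k)}e\|_\infty=O(k^\delta)$, which contradicts \eqref{eq:lower} and the choice of $f$.
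\end{proof}

\subsection{Amenable groups and complete metric approximation}\label{sec:amenable}
Let $G$ be unimodular, locally compact and second countable. Below, $K$ is always a symmetric, open, relatively compact neighbourhood of the identity. Put
\[
\partial_KF=KF\cap K(G\setminus F).
\]
A \emph{strong F{\o}lner sequence} is a sequence of compact sets of positive measure with $|\partial_KF_n|/|F_n|\to0$ for every $K$. Such sequences exist when $G$ is amenable \cite{OW}.

Let $\M=\N\,\overline\otimes\,\LL(G)$, and write $1_E$ for multiplication by the indicator of $E$ on $L_2(G)$. Let $\Pol(K)$ be the set of $x\in\M$ with $x1_E=1_{KE}x1_E$ for all Borel sets $E$. It is a self-adjoint subspace containing $1$. If $K_{n-1}^5\subset K_n$ for all $n$, the spaces $\Pol(K_n)$ form a polynomial filtration.

\begin{proof}[Proof of Theorem~\ref{thm:amenable}]
(1) The multiplier $T=T_{m_F}$ is unital, completely positive and symmetric. By unimodularity it is given by
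\[
T(x)=\frac1{|F|}\int_G1_{Fy}\,x\,1_{Fy}\,dy .
\]
Its range lies in $\Pol(K)$ whenever $FF^{-1}\subset K$. For any $K$ and $a\in\Pol(K)$, the commutator $[1_{Fy},a]$ has its range in that of $1_{(\partial_KF)y}$. Hence
\[
T(ax)-aT(x)=\frac1{|F|}\int_G1_{(\partial_KF)y}\,[1_{Fy},a]\,x\,1_{Fy}\,dy .
\]
The Cauchy--Schwarz inequality gives
\[
\|T(ax)-aT(x)\|_\infty\le2\big(|\partial_KF|/|F|\big)^{1/2}\|a\|_\infty\|x\|_\infty .
\]

Start with any $K_0$. Given $K_{n-1}$, choose a further term $F$ of the sequence with $|\partial_{K_{n-1}}F|\le4^{-n}|F|$, put $m_n=m_F$, and choose $K_n\supset K_{n-1}^5\cup FF^{-1}$. Then $T_{m_n}\in2\K_n$ with $\theta=1/2$, and Theorem~\ref{thm:abstract} gives the weak type estimate.

The symbols tend to $1$ uniformly on compact sets. So $T_{m_n}f\to f$ in operator norm when $f=a\otimes\lambda(\varphi)$, with $a\in L_1(\N)\cap\N$ and $\varphi\in C_c(G)*C_c(G)$. These elements span a dense subspace of $L_1$, and Lemma~\ref{lem:banach} applies.

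(2) By hypothesis there are finitely supported symbols tending pointwise to $1$ whose completely bounded norms tend to $1$. After averaging them with their conjugates and reflections, we may assume that they are real and symmetric.

Given a finite $K$ and $0<\varepsilon<1$, take one of these symbols with $\|T_m\|_{\cb}\le1+\varepsilon$ and $m\ge1-\varepsilon$ on $K$. Choose the factorization \eqref{eq:gilbert} with $\|\xi\|^2,\|\zeta\|^2\le1+\varepsilon$. For $s\in K$ and all $g$,
\[
\|\xi(sg)-\zeta(g)\|^2\le2(1+\varepsilon)-2m(s)\le4\varepsilon .
\]
Therefore $\|\xi(sg)-\xi(g)\|\le4\sqrt\varepsilon$, and $\|T_{m(s\,\cdot)-m}\|_{\cb}\le8\sqrt\varepsilon$. For $a\in\Pol(K)$,
\[
T_m(ax)-aT_m(x)=\sum_{s\in K}\big(\widehat a(s)\otimes\lambda_s\big)\,T_{m(s\,\cdot)-m}(x),
\]
which has norm at most $8|K|\sqrt\varepsilon\,\|a\|_\infty\|x\|_\infty$.

Given $K_{n-1}$, choose $m_n$ far enough along the sequence that this constant is at most $2^{-n}$. Then choose $K_n\supset K_{n-1}^5\cup\operatorname{supp}m_n$. We get $T_{m_n}\in4\K_n$ with $\theta=1/2$, and conclude as in (1).
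\end{proof}

\begin{remark}
Some hypothesis on the group is needed. Suppose that finitely supported symbols tend pointwise to $1$ and are of weak type $(1,1)$, uniformly over matrix coefficients. Then they are uniformly bounded. By interpolation with $L_2$, the multipliers are uniformly completely bounded on $L_p$ for each $1<p<2$, so the group is $L_p$-weakly amenable in the sense of \cite{WXY}. Lafforgue and de la Salle \cite{LS} showed that this fails for $SL_3(\mathbb Z)$ when $p<4/3$.
\end{remark}

\section{Radial H\"ormander multipliers}\label{sec:hormander}

We now prove Theorem~\ref{thm:hormander}, in the setting of Section~\ref{sec:radial}. We use that the distribution function of a sum satisfies the usual quasi-triangle inequality \cite{FK}. We may thus assume that $f\ge0$, that $m$ is real and that $\|m\|_{(s)}\le1$. By scaling, it is enough to prove the estimate at one fixed height.

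The contribution of $m(0)$ is a multiple of $T_{\kappa(|\cdot|)}$, which is bounded on $L_1$. The rest of the symbol is $\sum_{n\ge0}m(|g|)\chi(5^{-n}|g|)$. Split this sum into its five residue classes modulo $5$, and fix a class $r\in\{0,\dots,4\}$. Put $R_k=5^{r+5k-2}$, so that $\Lambda=5^5$. For $k\ge1$, let $T_k$ be the multiplier given by the term with $n=r+5(k-1)$. Its symbol is supported in
\begin{equation}\label{eq:band}
5R_{k-1}<|g|<R_k/25 .
\end{equation}

Choose $0<\varepsilon\le1$ with $D+\varepsilon+\frac12<s$. As a function of $u=|g|/R_k$, the symbol of $T_k$ is bounded in $H^s$ and supported in $(0,1/2)$. By the Cauchy--Schwarz inequality, its Fourier coefficients on $[-\pi,\pi]$ are summable against $(1+j)^{D+\varepsilon}$. Lemma~\ref{lem:atoms} therefore gives $T_k\in C\K_k$.

The partial sums of $\sum_kT_kf$ converge in $L_2$. It suffices to estimate $T=\sum_{k=1}^NT_k$ uniformly in $N$. We use the weights of Section~\ref{sec:stopping} for $f$ and this filtration, and we put
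\[
\Pi_k=T_{\kappa(|\cdot|/R_k)},\qquad \Delta_k=\Pi_k-\Pi_{k-1}.
\]
These maps are uniformly bounded on $L_1$ and $\M$. We have $\Pi_k\Pi_l=\Pi_k$ for $l>k$, and $\Delta_k^2\le\Pi_k^2-\Pi_{k-1}^2\le1$ on $L_2$.

\begin{lemma}\label{lem:energy}
There are self-adjoint elements $v_k\in L_1\cap\M$ and $v_k'\in L_1$ with
\[
\Delta_kf_{k-1}=v_k+v_k',\qquad \sum_k\|v_k\|_2^2\le C\tau(f),\qquad \sum_k\|v_k'\|_1\le C\tau(f).
\]
\end{lemma}

\begin{proof}
Put $u_k=\Pi_{k+1}f_{k-1}$. For self-adjoint $x\in L_1\cap\M$, Lemma~\ref{lem:test} applies to $\tau(u_kx)=\tau(f_{k-1}\Pi_{k+1}x)$. Lemma~\ref{lem:split} then gives $u_k=u_k^0+u_k^1$ with
\[
\|u_k^0\|_\infty\le C,\qquad \|u_k^0\|_1\le C\tau(f),\qquad \|u_k^1\|_1\le CE_{k-1}.
\]
Take $v_k=\Delta_ku_k^0$ and $v_k'=\Delta_ku_k^1$. The bound for $v_k'$ follows from \eqref{eq:E}.

Let $x$ be a self-adjoint contraction and $y=\Pi_kx$. The element $\Phi_k^{-1}(y)-y$ lies in $\Pol_{k+1}$, has operator norm at most $C$, and has $L_1$ norm at most $C\tau(\beta_k)$. By Lemma~\ref{lem:test} and \eqref{eq:E},
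\[
\big|\tau\big((f_{k-1}-f_k)y\big)\big|=\big|\tau\big(f_k(\Phi_k^{-1}(y)-y)\big)\big|\le CE_k .
\]
Since $\Pi_k(u_k-u_{k+1})=\Pi_k(f_{k-1}-f_k)$, it follows that
\[
\|\Pi_k(u_k^0-u_{k+1}^0)\|_1\le C(E_{k-1}+E_k).
\]
The elements $\Pi_ku_k^0$ and $\Pi_ku_{k+1}^0$ are bounded in $\M$. So their squared $L_2$ norms differ by at most $C(E_{k-1}+E_k)$. For every $n$, we conclude that
\begin{align*}
\sum_{k=1}^n\|v_k\|_2^2&\le\sum_{k=1}^n\big(\|\Pi_ku_k^0\|_2^2-\|\Pi_{k-1}u_k^0\|_2^2\big)\\
&\le\|u_n^0\|_2^2+\sum_{k=1}^{n-1}\big(\|\Pi_ku_k^0\|_2^2-\|\Pi_ku_{k+1}^0\|_2^2\big)\le C\tau(f).\qedhere
\end{align*}
\end{proof}

\begin{lemma}\label{lem:pieces}
Put $x_k=T_kv_k$. Then $\Psi_{k-1}(T_kf)=x_k+r_k$, where
\[
\sum_k\|x_k\|_2^2\le C\tau(f),\qquad \sum_k\|r_k\|_1\le C\tau(f).
\]
\end{lemma}

\begin{proof}
The first bound follows from Lemma~\ref{lem:energy}. The element $w_{k-1}^{-1}$ has degree at most $2R_{k-1}$, so $\Psi_{k-1}^{-1}$ changes lengths by at most $4R_{k-1}$. The symbol of $\Delta_k$ equals $1$ for $R_{k-1}\le|g|\le R_k/2$. By \eqref{eq:band}, $T_k^w=T_k^w\Delta_k$. Hence
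\[
r_k=T_k^w(v_k')+(T_k^w-T_k)(v_k).
\]
The first terms are summable in $L_1$ by Lemmas~\ref{lem:conj} and~\ref{lem:energy}.

For the second terms, let $l<k$ and consider the bilinear map $(b,v)\mapsto[T_k,L_{\Pi_{l+1}b}]v$. By \eqref{eq:comm}, its norm from $\M\times L_1$ to $L_1$ is at most $C\theta^{k-l}$. By H\"older's inequality, its norm from $L_1\times\M$ to $L_1$ is at most $C$. Since $\Pi_{l+1}\beta_l=\beta_l$, bilinear interpolation gives
\[
\|[T_k,L_{\beta_l}]v\|_1\le C\theta^{(k-l)/2}\|\beta_l\|_2\|v\|_2 .
\]
The same holds for $R_{\beta_l}$. Insert these bounds into \eqref{eq:tele} and \eqref{eq:tele2}, and recall that $\rho=(1+\eta)^2\theta^{1/2}<1$. We obtain
\begin{align*}
\sum_k\|(T_k^w-T_k)v_k\|_1&\le C\sum_{l<k}\rho^{k-l}\|\beta_l\|_2\|v_k\|_2\\
&\le C\Big(\sum_l\tau(\beta_l)\Big)^{1/2}\Big(\sum_k\|v_k\|_2^2\Big)^{1/2}\le C\tau(f).\qedhere
\end{align*}
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:hormander}]
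Define $Z_0=0$ and $Z_k=\Phi_k(Z_{k-1}+x_k)$. Then
\[
\Psi_N(Tf)=Z_N+\sum_{k=1}^N\Phi_N\cdots\Phi_k(r_k),
\]
and the last sum has $L_1$ norm at most $C\tau(f)$.

To use orthogonality, we compare $(Z_k)$ with a polynomial recursion. Put $Y_0=0$ and
\[
X_k=Y_{k-1}+x_k,\qquad Y_k=(1-\eta\beta_k)X_k(1-\eta\beta_k).
\]
These elements are self-adjoint. By induction, $Y_k$ has degree at most $3R_k$, so $Y_{k-1}$ is orthogonal to $x_k$ by \eqref{eq:band}. Since $(1-\eta\beta_k)^2\le1-\eta\beta_k$,
\[
\|Y_k\|_2^2+\eta\|\beta_k^{1/2}X_k\|_2^2\le\|X_k\|_2^2=\|Y_{k-1}\|_2^2+\|x_k\|_2^2 .
\]
Summing over $k$, we get
\[
\|Y_N\|_2^2+\eta\sum_k\|\beta_k^{1/2}X_k\|_2^2\le C\tau(f).
\]
Moreover,
\[
Z_k-Y_k=\Phi_k(Z_{k-1}-Y_{k-1})+\big(\Phi_k(X_k)-Y_k\big),
\]
and $\phi_k-(1-\eta\beta_k)=\eta^2\phi_k\beta_k^2$. Therefore
\[
\|Z_N-Y_N\|_1\le2\sum_k\|\beta_kX_k\|_1\le2\sum_k\tau(\beta_k)^{1/2}\|\beta_k^{1/2}X_k\|_2\le C\tau(f).
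\]

We have obtained the Calder\'on--Zygmund decomposition
\[
w_N^*T(f)w_N=Y_N+W,\qquad \|Y_N\|_2^2\le C\tau(f),\qquad \|W\|_1\le C\tau(f).
\]
Let $e_0$ be the projection of Lemma~\ref{lem:weights} and $c=w_N^{-1}e_0$, so that $\|c\|_\infty\le\sqrt2$. Then
\[
Tf=c^*Y_Nc+c^*Wc+e_0^\perp T(f)+e_0T(f)e_0^\perp .
\]
Apply Chebyshev's inequality at height $1$ to the first two terms. Each of the last two has a support projection of trace at most $\tau(e_0^\perp)\le4\tau(f)$. Hence $\tau\big(1_{(2,\infty)}(|Tf|)\big)\le C\tau(f)$, uniformly in $N$.
\end{proof}

\end{document}
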